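\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\ga}{\mathfrak a}
\newcommand{\p}{\mathfrak p}
\newcommand{\cP}{\mathcal P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm U}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title{Lower bounds for Maass forms with the expected exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
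Brumley and Marshall proved that a compact congruence quotient of a non-split simple Lie group with a rational Cartan involution carries Laplace eigenfunctions of sup norm $\gg\lambda^\delta$, for an ineffective $\delta>0$. For all such groups of classical type, and all of real rank one, we show that one may take $\delta=(d-e)/2$. Here $d$ is the dimension of the manifold and $e$ is that of a split symmetric space with the same Weyl group. This is the exponent suggested by the relative Langlands program. For the twelve remaining real groups we obtain smaller explicit exponents. In particular, every $\delta<3/13$ is admissible in all cases.
\end{abstract}
\maketitle

\section{Introduction}

On a closed Riemannian manifold of dimension $d$, a solution of $(\Delta+\lambda^2)\psi=0$ with $\|\psi\|_2=1$ satisfies $\|\psi\|_\infty\ll(1+\lambda)^{(d-1)/2}$. In negative curvature most eigenfunctions should be far smaller. Rudnick and Sarnak \cite{RS} nevertheless found arithmetic hyperbolic $3$-manifolds on which $\|\psi\|_\infty\gg\lambda^{1/2}$ infinitely often. Mili\'cevi\'c \cite{Mi} extended this to a larger class by amplification, and Brumley and Marshall \cite{BM} used his method to prove power growth on general non-split groups. Their exponent is ineffective. The subject of this paper is its size.

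\subsection{Statement of results}

Throughout, $F$ is a totally real field, $v_0$ is a real place, and $G$ is a connected anisotropic semisimple $F$-group satisfying the hypotheses of \cite[Theorem 1.1]{BM}:
\begin{enumerate}
\item $G_{v_0}$ is $\R$-almost simple, and neither compact nor split;
\item $G$ is compact at the other real places;
\item some $F$-involution $\theta$ of $G$ is a Cartan involution at $v_0$.
\end{enumerate}
Let $S$ be the symmetric space of $G_{v_0}$, with dimension $d$ and rank $r$. Put
\[
e=r+\#\{\text{positive indivisible restricted roots}\}.
\]
Then $d>e$, because $G_{v_0}$ is not split. We call $G$ \emph{classical} if it has type $A$, $B$, $C$ or $D$, trialitarian forms being excluded. A \emph{Maass form} is a joint eigenfunction of the invariant differential operators on $S$.

\begin{theorem}\label{main}
Suppose that $G$ is classical or that $r=1$. Let $\Gamma\subset G(F)$ be an arithmetic subgroup. For all large $T$ there is a Maass form $\psi$ on $\Gamma\backslash S$ with
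\[
\|\psi\|_2=1,\quad(\Delta+\lambda^2)\psi=0,\quad T\leqslant\lambda\leqslant2T,\quad\text{and}\quad\|\psi\|_\infty\gg\lambda^{(d-e)/2}.
\]
\end{theorem}

The congruence manifolds of \cite{BM} are finite unions of such quotients. If $G_{v_0}$ is a complex group, then $d-e$ is its number of positive roots. The other values are as follows, with $p\geqslant r$.
\[
\begin{array}{c|c||c|c}
G_{v_0}&d-e&G_{v_0}&d-e\\ \hline
\SO(p,r)&r(p-r-1)&\SO^*(2n)&n(n-1)-r(r+1)\\
\SU(p,r)&r(2p-r-1)&\SL_n(\HH)&3n(n-1)/2\\
\Sp(p,r)&r(4p-r-1)&F_4^{-20}&14
\end{array}
\]

\subsection{Remarks on the main theorem}

Let $H$ be the identity component of $G^\theta$. The conjectures of Sakellaridis and Venkatesh \cite{SV} suggest that forms with a nonzero $H$-period come from a group whose Weyl law has exponent $e$. Their mean square period should then have size $\lambda^{d-e}$. This is the sense in which our exponent is the expected one; compare \cite[\S2.4]{BM2}. In rank one it equals $(d-2)/2$, which is within $1/2$ of the universal upper bound. We prove no matching upper bound.

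The closest earlier result is \cite[Theorem 2.1]{BM2}. It gives the same exponent, with a logarithmic loss, for orthogonal groups of quadratic forms in an even number of variables, and improves on \cite{Do}. It is finer than Theorem \ref{main} in producing a Hecke eigenform near every sufficiently regular spectral parameter. Lapid and Offen \cite{LO} obtained the exponent on certain quotients of $\SL_n(\C)$ from a period formula, subject to bounds for $L$-values. We do not treat the level aspect considered in \cite{BM}.

For classical groups we use the stabilized twisted trace formula \cite{MW2} and the classification of Arthur and Mok \cite{Ar,Mok}. The results left open in those works are supplied by the preprints \cite{AGIKMS,HD}, on which Theorem \ref{main} therefore depends. The case of $F_4^{-20}$ and the next theorem do not use them.

\subsection{An effective exponent for the remaining groups}

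Take $G$ to be adjoint, which does not change $S$. Let $i(S)$ be the least codimension of a proper totally geodesic submanifold of $S$. Let $\tilde\alpha$ be the highest restricted root and $\rho$ the half-sum of the positive ones, counted with multiplicity. Put
\[
\kappa=\min\{i(S),\langle\rho,\tilde\alpha^\vee\rangle\}.
\]
For a nonzero cocharacter $\nu$ of a maximal $F$-torus of $H$, let $a=\sum_{\alpha>0}|\langle\alpha,\nu\rangle|$, the sum being over absolute roots of $G$. Let $b$ be the same sum for $H$.

\begin{theorem}\label{amp}
Let $G$ be of any type, let $\Gamma\subset G(F)$ be arithmetic, and let
\[
0<\delta<\delta_0:=\frac\kappa2\cdot\frac{2b-a+1}{a+1}.
\]
Then $\Gamma\backslash S$ carries a sequence of nonzero Maass forms with $\lambda\to\infty$ and $\|\psi\|_\infty\gg\lambda^\delta\|\psi\|_2$.
\end{theorem}

An absolutely simple trialitarian group cannot satisfy (1) and (3). Indeed, the Satake diagram of $\theta$ is Galois stable, and in type $D_4$ only the split and compact diagrams have a symmetry of order three. The groups outside Theorem \ref{main} are therefore the following. We take $i(S)$ from \cite{BO,BOR}.
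\[
\begin{array}{c|cccccc}
G_{v_0}&D_4(\C)&G_2(\C)&F_4(\C)&E_6(\C)&E_7(\C)&E_8(\C)\\ \hline
\kappa&7&6&16&22&34&58\\
a,b&12,6&12,6&32,16&32,16&54,27&116,58\\
\delta_0&7/26&3/13&8/33&1/3&17/55&29/117\\[6pt]
G_{v_0}&E_6^{2}&E_6^{-14}&E_6^{-26}&E_7^{-5}&E_7^{-25}&E_8^{-24}\\ \hline
\kappa&11&11&10&17&17&29\\
a,b&16,8&22,14&22,16&27,15&34,22&58,34\\
\delta_0&11/34&77/46&55/23&17/14&187/70&319/118
\end{array}
\]
For the complex groups, $\nu$ is the fundamental coweight of $H$ with least $b$. For $E_6^2$ and $E_7^{-5}$ it is a minuscule coweight of $G$. Otherwise it is the coroot of a long root of the largest simple factor of $H$. These exponents fall well short of $(d-e)/2$, which we are unable to reach for these groups. Together the two theorems give the following.

\begin{cor}
In \cite[Theorem 1.1]{BM} one may take any $\delta<3/13$, independently of $G$.
\end{cor}

\subsection{A concrete example}

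Let $Y$ be any closed manifold covered by quaternionic hyperbolic $n$-space, $n\geqslant2$, or by the octonionic hyperbolic plane. By \cite{Co,GS}, $Y$ is arithmetic. It therefore comes from a quaternionic Hermitian form or an Albert algebra over a totally real field. Condition (3) holds for the reflection in a negative line, or in a suitable diagonal idempotent. Thus \emph{every} such $Y$ has eigenfunctions with
\[
\|\psi\|_\infty\gg\lambda^{2n-1}\|\psi\|_2,\qquad\text{respectively}\qquad\|\psi\|_\infty\gg\lambda^{7}\|\psi\|_2.
\]
Likewise, compact complex hyperbolic $n$-manifolds defined by Hermitian forms over CM fields admit the exponent $n-1$.

\subsection{The method of proof}

We follow the plan of Rudnick and Sarnak. The squared $H$-periods up to frequency $T$ add up to about $T^d$, so it is enough to show that they are supported on $O(T^e)$ spectral parameters. It was proposed in \cite[Appendix A]{BM} that sparsity be deduced from Sakellaridis' local constraints on distinguished representations. We exploit those constraints after transferring to $\GL_N$, where they determine the shape of the global parameter or force it to be Galois invariant. We then descend its cuspidal constituents to smaller groups, and count them there. The level must stay bounded at each step. Two cases require theta series, as in \cite{RS,BM2}. The endoscopic classification has been used for other counting problems in \cite{Ka,MS}.

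Theorem \ref{amp} uses the amplifier of \cite{BM}. Positivity replaces all estimates for $p$-adic orbital integrals, which were the source of ineffectivity.

\section{Notation}

\subsection{Adelic quotients}

Maass forms pull back under finite covers. We may therefore assume that $G$ is adjoint and that $\Gamma=G(F)\cap K$, where $K=\prod K_v$ is compact open in $G(\A_f)$. Let $o\in S$ be the point fixed by $\theta$, and $K_\infty$ its stabilizer in $G(F_\infty)$. Then $Y=\Gamma\backslash S$ is a component of
\[
Y_K=G(F)\backslash G(\A)/KK_\infty.
\]
Write $[H]=H(F)\backslash H(\A)$ and $\cP_H(\psi)=\int_{[H]}\psi$. The image of $[H]$ in $Y_K$ is finite.

Spectral parameters $\xi\in\ga_\C^*$ are normalized so that the tempered ones are real. We call $\xi\in\ga^*$ \emph{distinguished} if some Maass form $\psi$ on $Y_K$ with parameter $\xi$ has $\cP_H(\psi)\ne0$. We can then take $\psi$ in an irreducible automorphic representation $\pi$. Each finite component $\pi_v$ has a nonzero $H(F_v)$-invariant functional.

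\subsection{Infinitesimal characters}

An infinitesimal character of a real reductive group is a Weyl orbit in $X^*\otimes\C$, where $X^*$ is the character lattice of a maximal torus. Real parts are taken with respect to $X^*\otimes\R$. For $\GL_m$ over a number field, it consists of $m$ complex numbers for each complex embedding. We call these its \emph{entries}. Put
\[
[n]=\{\tfrac{n-1}2,\tfrac{n-3}2,\dots,\tfrac{1-n}2\},
\]
and call a translate of $[n]$ a \emph{string} of length $n$. If $\tau$ is unitary cuspidal on $\GL_m$, then $\tau[n]$ denotes the isobaric sum of the $\tau|\det|^j$ with $j\in[n]$.

We use two theorems of Jacquet and Shalika \cite{JS}. An isobaric sum is determined by almost all of its Satake parameters. The \emph{exponents} $\log_{q_v}|z|$ of the Satake parameters $z$ of a unitary cuspidal representation lie in $(-\frac12,\frac12)$.

For a reductive group $M$ over a number field $k$, let $A_M$ be its maximal split central torus. Let $A_M^+$ be the identity component of the real points of the maximal $\Q$-split subtorus of $\Res_{k/\Q}A_M$. A family of representations has \emph{bounded level} if each member has a nonzero vector fixed by one given compact open subgroup.

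\subsection{Classical groups}\label{classical}

Either $G$ is absolutely simple, and we put $k=F$, or $G_{v_0}$ is complex. In the latter case $\theta$ interchanges the two geometric factors. Hence $G=\Res_{E/F}H_E$, where $E/F$ is quadratic, complex at $v_0$, and split at the other real places; we put $k=E$.

If $G$ is classical, it is the restriction of scalars of the adjoint group of a $k$-group $G^c$, the connected unitary group of an algebra with involution. We regard $A_1$ as $B_1$ and $D_3$ as $A_3$. Let $k'$ be the center of the algebra. Let $\iota$ be the induced automorphism of $k'$, which is trivial unless the type is $A$. Let $N$ be the dimension of the standard representation of the dual group.

If $G$ is absolutely simple, then $k'$ is a field. For otherwise $G=\PGL_1(B)$ with $B$ a division algebra, and $G_{v_0}=\PGL_n(\HH)$ with $n\geqslant2$. The outer automorphism $\theta$ would give $B\simeq B^{\rm op}$, so that $B$ would have index at most two, which is absurd.

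If $G_{v_0}=\PGL_n(\C)$ with $n\geqslant3$, then $H$ is a projective unitary group for a CM extension $F_1/F$, and $k'=E\otimes_FF_1$. This fails to be a field only if $F_1=E$, which forces $F=\Q$. We call this the \emph{inner case}.

\section{A comparison of spectral counts}

\subsection{The distinguished spectrum}

\begin{prop}\label{sparse}
Under the hypotheses of Theorem \ref{main}, there is a finite union of hyperplanes $\mathcal W\subset\ga^*$ such that the number of distinguished $\xi\notin\mathcal W$ with $\|\xi\|\leqslant T$ is $O(T^e)$.
\end{prop}

\subsection{Proof of Theorem \ref{main}}

Push the Haar measure of $[H]$ forward to $Y_K$, and let $\mu$ be its restriction to $Y$. This is a nonzero positive combination of finitely many point masses. Let $\psi_i$ be an orthonormal basis of Maass forms on $Y$. The small-time asymptotics of the heat kernel and Karamata's theorem give
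\[
\sum_{\lambda_i\leqslant T}|\mu(\psi_i)|^2\sim CT^d,\qquad C>0.
\]
The pre-trace formula gives the standard local bound
\[
\sum_{\|\Re\xi_i-\xi\|\leqslant1}|\psi_i(x)|^2\ll(1+\|\xi\|)^{d-r};
\]
see \cite{DKV} or \cite[\S4.1]{BM}. Enlarge $\mathcal W$ to be Weyl invariant and to contain the root hyperplanes. A non-real $\xi_i$ is Weyl conjugate to $\overline{\xi_i}$, so its real part lies in $\mathcal W$. By the local bound, the forms with $\lambda_i\leqslant 2T$ and $\Re\xi_i\in\mathcal W$ contribute $O(T^{d-1})$.

Put $\mu_\xi=\sum_{\xi_i=\xi}\overline{\mu(\psi_i)}\psi_i$, so that $\mu(\mu_\xi)=\|\mu_\xi\|_2^2$. We have shown that the sum of $\|\mu_\xi\|_2^2$ over real $\xi\notin\mathcal W$ with $T\leqslant\lambda\leqslant2T$ is $\gg T^d$. If $\mu_\xi\neq0$, then $\xi$ is distinguished, as one sees by extending $\mu_\xi$ by zero to $Y_K$. By Proposition \ref{sparse}, some term therefore has $\|\mu_\xi\|_2^2\gg T^{d-e}$. For this term,
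\[
\|\mu_\xi\|_\infty\gg\mu(\mu_\xi)=\|\mu_\xi\|_2^2\gg T^{(d-e)/2}\|\mu_\xi\|_2.\qed
\]

\subsection{Three auxiliary results}

We shall deduce Proposition \ref{sparse} from the following statements, which are proved in Sections \ref{endoscopy} and \ref{cuspidal}. In the first two, $k$ is any number field and $w$ is an archimedean place. A family \emph{has exponent $f$} if its members have $O(T^f)$ distinct infinitesimal characters of norm at most $T$.

\begin{prop}\label{weyl}
Let $M/k$ be connected reductive, and let $e(M)$ be the dimension of the symmetric space of $(M/A_M)(k_w)$. Consider a family of discrete automorphic representations of $M$ of bounded level, with a fixed character on $A_M^+$. Suppose that their infinitesimal characters $\zeta$ satisfy:
\begin{itemize}
\item $\Re\zeta_w$, and $\zeta_v$ for archimedean $v\ne w$, are bounded;
\item $\zeta_w$ is purely imaginary on the coroots.
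\end{itemize}
Then the family has exponent $e(M)$. If the central component of $\zeta_w$ is bounded, it has exponent $e(M_{\rm der})$.
\end{prop}

Let $k'$ be $k$ or a quadratic extension. A family of unitary cuspidal representations $\tau$ of $\GL_m/k'$ is \emph{admissible} if it has bounded conductor, its entries above $w$ are purely imaginary, and its other entries are bounded.

\begin{prop}\label{selfdual}
Consider an admissible family, and put $l=\lfloor m/2\rfloor$.
\begin{enumerate}
\item[(a)] Suppose that $k'=k$ and $\tau^\vee\simeq\tau\otimes\eta$, for a fixed $\eta$ with $\eta^2=1$. The family has exponent $l(l+1)$ if $w$ is real, and $m(m+1)/2$ if $w$ is complex.
\item[(b)] In (a), let $w$ be real and $m=2l$. Suppose that at some real place $v_1$ we have $\eta_{v_1}=1$, and no $\tau_{v_1}$ has a symplectic Langlands parameter. Then the family has exponent $l^2$.
\item[(c)] Suppose that $k'/k$ is quadratic and $\tau$ is conjugate self-dual. The family has exponent $m(m+1)/2$ if $w$ is real, and $m^2$ if $w$ is complex. If $w$ is real and the sum of the entries at each embedding above $w$ is fixed, it has exponent $m(m+1)/2-1$.
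\end{enumerate}
\end{prop}

\begin{prop}\label{transfer}
Let $G^c$ be as in Section \ref{classical}, with $k'$ a field. Consider a family of automorphic representations of $G^c$ of bounded level. For each member there is an isobaric representation
\[
\Pi=\boxplus_i\,\tau_i[n_i]
\]
of $\GL_N/k'$ whose infinitesimal character, and whose Satake parameters outside a fixed finite set, are the images of those of the member. The $\tau_i$ are unitary cuspidal on $\GL_{m_i}/k'$, satisfy $\tau_i^\vee\simeq\tau_i^\iota$, and have uniformly bounded conductor.
\end{prop}

Weak transfer for these groups is due to Shin \cite{Shi}, following Arthur. The additional point here is the bound on the conductor.

\section{Bounds for the distinguished spectrum}

We now prove Proposition \ref{sparse}. Until Section \ref{inner}, $G$ is classical and $k'$ is a field.

\subsection{The shape of the parameter}

Let $\xi$ be distinguished, with associated $\psi\in\pi$. Fix representatives $g_j\in G(\A_f)$ for the components of $Y_K$. For some $j$ the function $x\mapsto\psi(xg_j)$ on $G^c(\A_k)$ is nonzero. It has bounded level, and its Satake parameters and infinitesimal character are those induced by $\pi$. Proposition \ref{transfer} thus attaches to $\xi$ a representation $\Pi=\boxplus\,\tau_i[n_i]$. The entries of the $\tau_i$ away from $v_0$ are bounded, since $\pi$ is trivial at the other real places.

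The infinitesimal character of $\pi_{v_0}$ is $i\xi+\rho_L$, where $L$ is the centralizer of $\ga$. At each embedding above $v_0$, the entries of $\Pi$ therefore consist, up to an overall sign, of strings $it+[\ell]$ and a fixed multiset $R$, as listed below. The $t_j$ are coordinates of $\xi$, and in the first two rows their sum is zero.
\[
\begin{array}{l|c|c|c|c}
G_{v_0}&t&\ell&R&e\\ \hline
\SL_n(\C),\ n\geqslant3&t_1,\dots,t_n&1&\emptyset&n(n+1)/2-1\\
\SL_n(\HH)&t_1,\dots,t_n&2&\emptyset&n(n+1)/2-1\\
\SO_{2r}(\C)&\pm t_1,\dots,\pm t_r&1&\emptyset&r^2\\
\SO_{2r+1}(\C)&\pm t_1,\dots,\pm t_r&1&\emptyset&r(r+1)\\
\Sp_{2r}(\C)&\pm t_1,\dots,\pm t_r&1&[1]&r(r+1)\\
\SU(p,r)&\pm t_1,\dots,\pm t_r&1&[p-r]&r(r+1)\\
\SO(p,r),\ p+r\text{ odd}&\pm t_1,\dots,\pm t_r&1&[p-r-1]&r(r+1)\\
\SO(p,r),\ p+r\text{ even}&\pm t_1,\dots,\pm t_r&1&[p-r-1],[1]&r(r+1)\\
\Sp(p,r)&\pm t_1,\dots,\pm t_r&2&[2p-2r+1]&r(r+1)\\
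\SO^*(4r)&\pm t_1,\dots,\pm t_r&2&\emptyset&r(r+1)\\
\SO^*(4r+2)&\pm t_1,\dots,\pm t_r&2&[1],[1]&r(r+1)
\end{array}
\]
Let $\mathcal W$ be the set on which two of the forms $t$ agree or one vanishes, and assume that $\xi\notin\mathcal W$. Let $m_*$ be the number of nonempty strings in the relevant row. For any $z$ central in $\operatorname{Lie}\widehat L$, the image of $z+\rho_L$ is likewise a union of $m_*$ strings.

Our local input is the theorem of Sakellaridis \cite[Theorem 1.2.1]{Sak}, in the form explained in \cite[Appendix A]{BM}. Let $G$ be split at a finite place $v$. Let $L_v$ be the $\theta$-stable Levi of a minimal $\theta$-split parabolic; it has the same type as $L$. Then an unramified $H(F_v)$-distinguished representation has Satake parameter
\begin{equation}\label{sak}
\delta_{L_v}^{1/2}\chi,\qquad\chi\text{ an unramified character of }L_v,\quad\chi\circ\theta=\chi^{-1}.
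\end{equation}
Here $\delta_{L_v}$ is the modular character of a Borel subgroup of $L_v$, and $\theta$ is trivial on the derived group of $L_v$.

Call $\tau_i$ \emph{principal} if $n_i=\ell$.

\begin{lemma}\label{shape}
At each embedding above $v_0$, the entries of the principal constituents are the numbers $it$, each taken once, together with at most two zeros. Two zeros occur only for $\SO(r+2,r)$.
\end{lemma}

\begin{proof}
The decomposition of $\Pi$ partitions its entries into $\sum m_i$ strings, of lengths $n_i$, centered at the entries of the $\tau_i$. If $G_{v_0}$ is complex, all entries are imaginary. Hence all $n_i=1$, and we are done.

Otherwise, take a place $v$ at which $G$ splits and all data are unramified. A string centered in $(-\frac12,\frac12)$ meets $(-\frac12,\frac12]$ exactly once. So exactly $\sum m_i$ exponents of $\Pi$ at a place above $v$ lie in the latter interval. By \eqref{sak}, these exponents form $m_*$ strings, each meeting the interval at most once. Hence $\sum m_i\leqslant m_*$.

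Return to $v_0$. The nonreal strings in the table have distinct imaginary parts. When $R$ is listed as two strings, it contains $0$ twice. A partition into at most $m_*$ strings must therefore keep every nonreal string intact, and divide $R$ into the listed number of strings. If this number is two, both strings contain $0$. By inspection, a string of length $\ell$ in this division of $R$ equals $\{0\}$, and there are two of them only for $\SO(r+2,r)$.
\end{proof}

The principal constituents thus lie in admissible families, and their infinitesimal characters determine $\xi$ up to $O(1)$ possibilities. The case of two zeros needs a global argument, for which we use the period relation of \cite{RS,BM2}.

\begin{lemma}\label{theta}
If $G^c_{v_0}=\SO(r+2,r)$, then some $m_i$ equals $1$.
\end{lemma}

\begin{proof}
Write $G^c=\U(V)^0$, where $V$ is a quadratic space over $D=F$ or a skew-Hermitian space over a quaternion division algebra $D$. At $v_0$, the involution $\theta$ is conjugation by $s=\operatorname{diag}(1_{r+2},-1_r)$. By Skolem--Noether, a multiple of $s$ is rational. Since $\tr s=2$, the element $s$ is itself rational. Hence $V=V_+\oplus V_-$ over $F$.

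The group $H_+=\U(V_+)^0$ has normal image in $H$. Integrating first over $[H_+]$ in $\cP_H(\psi)$, we see that the pullback $\phi$ of some right translate of $\psi$ has nonzero $H_+$-period.

Let $W$ be the hyperbolic space of the opposite type with $\dim_DW=2\dim_DV_-$. Then $\U(W)$ is a form of $\Sp_{2r}$. Lift $\phi$ to $\U(W)$ using a Schwartz function $\Phi$ on $\operatorname{Hom}_D(V_-,V)(\A)$. By Witt's theorem, the isometric embeddings $V_-\to V$ form one $G^c(F)$-orbit, and the inclusion $j$ has stabilizer $H_+$. The Fourier coefficient of the lift indexed by the form on $V_-$ is therefore
\[
\int_{H_+(\A)\backslash G^c(\A)}\Phi(g^{-1}j)\int_{[H_+]}\phi(hg)\,dh\,dg.
\]
This is nonzero when $\Phi$ is concentrated near $j$.

Let $\pi'$ be an irreducible subquotient of the lift. By the unramified theta correspondence \cite{Ra}, the Satake parameters satisfy $c(\Pi_v)=\eta_vc(\pi'_v)\oplus1$ for almost all $v$, where $\eta$ is the discriminant character of $V$. The representation $\pi'$ has a weak transfer to $\GL_{2r+1}$: apply \cite{Shi} and \cite{Ba} to the factors of its cuspidal support. By Jacquet--Shalika, the cuspidal support of $\Pi$ contains the trivial character of $\GL_1$.
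\end{proof}

In every row of the table except the first two, we conclude that
\begin{equation}\label{ranks}
\sum_{\tau_i\text{ principal}}\lfloor m_i/2\rfloor\leqslant r.
\end{equation}
For $\SO(p,r)$, $\Sp(p,r)$ and $\SO^*(2n)$ we have $k'=F$. For each of the finitely many choices of $(m_i)$, Proposition \ref{selfdual}(a) and \eqref{ranks} then bound the number of $\xi$ by $O(T^{r(r+1)})$. This proves Proposition \ref{sparse} for these groups.

\subsection{Galois descent}

For $\SU(p,r)$ and the complex groups we descend further, to a subfield $k_0$ of index two in $k'$. For $\SL_n(\C)$, let $k_0$ be the quadratic extension of $F$ in $k'=EF_1$ other than $E$ and $F_1$; it splits at $v_0$. In the other cases let $k_0=F$. Let $\sigma$ generate $\operatorname{Gal}(k'/k_0)$.

\begin{lemma}
In these cases $\Pi^\sigma\simeq\Pi$.
\end{lemma}

\begin{proof}
It is enough to compare unramified components. There is nothing to check at places of $k_0$ which are inert in $k'$.

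For $\SU(p,r)$ we have $\sigma=\iota$, and we must show that $\pi_v$ is self-dual when $v$ splits in $k'$. Here $\theta$ is geometrically inner, so it acts on a stable maximal torus by a Weyl element. Composing it with the long Weyl element of $L_v$ inverts \eqref{sak}, as required.

Now let $G_{v_0}$ be complex. If $v$ splits in $E$, then $G(F_v)=H(F_v)^2$, and distinction gives $\pi_v^\theta\simeq\pi_v^\vee$. This suffices in types $B$, $C$ and $D$. In type $A$, the same relation holds when $v$ is inert in $E$ and split in $F_1$, by Flicker's theorem on $\GL_n(E_v)/\GL_n(F_v)$ \cite{Fl}. In both situations $\Pi_v^{\sigma\iota}\simeq\Pi_v^\vee\simeq\Pi_v^\iota$, since $\sigma\iota$ generates $\operatorname{Gal}(k'/F_1)$. At the remaining places the Frobenius element is $\sigma$.
\end{proof}

By Lemma \ref{shape}, the principal constituents are distinct in these cases, and $\sigma$ permutes them. A fixed constituent $\tau$ is the base change of a unitary cuspidal representation $\tau_0$ over $k_0$. This is unique up to twisting by the character $\eta$ of $k'/k_0$, and the lift is compatible with local base change everywhere \cite[Ch.~3, Theorems 4.2 and 5.1]{AC}. Thus $\tau_0$ has the same entries as $\tau$. Its conductor is bounded, because $\varepsilon(s,\tau)=\varepsilon(s,\tau_0)\varepsilon(s,\tau_0\otimes\eta)$. So $\tau_0$ lies in an admissible family.

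\medskip\noindent\emph{The groups $\SU(p,r)$, $\SO_{2r+1}(\C)$ and $\Sp_{2r}(\C)$.} A fixed $\tau$ is self-dual, so $\tau_0^\vee$ is $\tau_0$ or $\tau_0\otimes\eta$. It contributes the exponent $l(l+1)$, with $l=\lfloor m/2\rfloor$. A pair $\{\tau,\tau^\sigma\}$ on $\GL_l$ is determined by $\tau$, and contributes $l(l+1)/2$ by Proposition \ref{selfdual}(a) or (c). The principal constituents have total dimension at most $2r+1$, so the numbers $l$ have sum at most $r$. The total exponent is therefore at most $r(r+1)$.

\medskip\noindent\emph{The group $\SO_{2r}(\C)$, $r\geqslant4$.} If there are several $\sigma$-orbits, then each has $l\leqslant r-1$, and so $\sum l(l+1)\leqslant r^2$. A single pair contributes $r(r+1)/2\leqslant r^2$. There remains the case where $\Pi$ is cuspidal.

Groups of type $D$ over totally imaginary fields are isotropic \cite[Theorem 6.25]{PR}. Hence $F$ has a real place $v_1\neq v_0$, and $\eta_{v_1}=1$. The entries of $\tau_0$ there are $\pm(r-1),\dots,\pm1,0,0$. As $\tau_{0,v_1}$ is generic and unitary, each irreducible summand of its parameter is the twist of a unitary one by $|\cdot|^x$ with $|x|<\frac12$. The entries are integers, so $x=0$. The entry $1$ therefore comes from the orthogonal representation $\operatorname{Ind}_{\C^\times}^{W_\R}(z/\bar z)$, which occurs once. So the parameter is not symplectic, and Proposition \ref{selfdual}(b) gives the exponent $r^2$.

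\medskip\noindent\emph{The groups $\SL_n(\HH)$ and $\SL_n(\C)$.} The principal constituents have total dimension $n$. For $\SL_n(\HH)$, each contributes $m(m+1)/2$ by Proposition \ref{selfdual}(c).

For $\SL_n(\C)$ and a fixed $\tau$, we know that $\tau_0^{\iota\vee}$ is $\tau_0$ or $\tau_0\otimes\eta$. Fix a unitary Hecke character $\chi$ of $k_0$ extending the character of $E/F$. Then $\chi\chi^\iota=\eta$, so $\tau_0$ or $\tau_0\otimes\chi$ is conjugate self-dual for $k_0/F$. Thus $\tau$ again contributes $m(m+1)/2$. A pair on $\GL_m$ contributes $m^2\leqslant\frac12(2m)(2m+1)-1$.

In both cases the total is at most $n(n+1)/2-1$, unless there is only one principal constituent. Its entries then have sum zero, and the last assertion of Proposition \ref{selfdual}(c) gives the same bound.

\subsection{The inner case}\label{inner}

Here $G^c=\GL_1(B)$ for a division algebra $B$ over $E$. Its only elliptic endoscopic group is $\GL_n$. Lemma \ref{descent} below therefore gives a transfer $\Pi=\tau[j]\boxplus\dots\boxplus\tau[j]$ of bounded level, trivial on $A_{\GL_n}^+$. The entries are distinct and imaginary, so $\Pi$ is cuspidal.

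At almost all primes split in $E$, the group $H$ is embedded in $\PGL_n\times\PGL_n$ by $h\mapsto(h,{}^th^{-1})$. The two components of $\Pi$ at such a prime are therefore isomorphic. As above, $\Pi$ descends to $\GL_n/\Q$ with bounded conductor. Proposition \ref{weyl} gives the exponent $n(n+1)/2-1$.

\subsection{The octonionic plane}

The one remaining group of rank one is $G=\operatorname{Aut}(J)$, where $J$ is an Albert algebra with totally definite coordinate octonions. The group $H$ is a form of $\operatorname{Spin}_9$, and is the stabilizer of a primitive idempotent $x_0\in J$.

Let $\mathcal G$ be the adjoint group of type $E_7$ attached to $J$. It has a parabolic subgroup with unipotent radical $J$, and receives a dual pair $G\times\SL_2$. The upper unipotent subgroup of $\SL_2$ is the line through $1\in J$, and the diagonal torus maps to the center of the Levi. For compact $F_4$, the relation of this pair to $\operatorname{Spin}_9$-periods is studied in \cite{Sha}.

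We use the automorphic minimal representation $\Theta$ of $\mathcal G$ and the following known properties \cite{HS,GaSa,KS,Sav}.
\begin{itemize}
\item For $f\in\Theta$, the Fourier coefficient $f_x$ at $x\in J$ vanishes unless $x$ has rank at most one. In rank one, $f\mapsto f_x(1)$ is nonzero and is a product of local functionals which are unique up to scalars.
\item At a real place, the Casimir operator of $\SL_2$ acts as an affine function of that of $G$. The infinitesimal character $z$ of $\SL_2$ corresponds to $\frac12(z,5,3,1)$.
\end{itemize}
Since $H(F_v)$ is perfect, uniqueness shows that $f_{x_0}$ is left $H(\A)$-invariant.

Let $\xi$ be distinguished, with associated form $\psi$, and put
\[
\phi(h)=\int_{[G]}f(gh)\psi(g)\,dg,\qquad h\in\SL_2(\A).
\]
Its infinitesimal character is a fixed real multiple of $i\xi$ at $v_0$, and is fixed at the other real places. As $G$ is anisotropic, $J$ has no rank one element of trace zero. The constant term of $\phi$ therefore involves only $f_0$. The exponents of $f_0$ along the center of the Levi lie in a finite set, determined by the infinitesimal character of $\Theta$. So $\phi$ is cuspidal for all but finitely many $\xi$.

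It remains to arrange that $\phi\ne0$ at bounded level. Fix $f'\in\Theta$ with $f'_{x_0}(1)\neq0$, and an open subgroup $K'\subset K$ fixing $f'$. Let $\Phi=\Phi_f\Phi_\infty$ be a Schwartz function on $J(\A)$. Convolving $f'$ along $J(\A)$ with the Fourier transform of $\Phi$ gives a smooth vector $f$ with
\[
f_x(g)=\Phi(g^{-1}x)f'_x(g),\qquad g\in G(\A).
\]
The elements of rank one and trace one form a closed subvariety $X\simeq G/H$. Fix $\Phi_f$ so that its restriction to $X(\A_f)$ is the characteristic function of $K'x_0$. This fixes the level of $f$.

Take $\Phi_\infty\geqslant0$ concentrated near $x_0$. By the Hasse principle for $H$, we have $X(F)\cap G(\A)x_0=G(F)x_0$. The first Fourier coefficient of $\phi$ at the identity thus unfolds to
\[
\int_{H(\A)\backslash G(\A)}\Phi(g^{-1}x_0)f'_{x_0}(g)\,\cP_H(\psi(\cdot\,g))\,dg.
\]
This is nonzero once the support of $\Phi_\infty$ is small enough. Proposition \ref{weyl} for $\SL_2$ now gives the exponent $2=e$, which completes the proof of Proposition \ref{sparse}.\qed

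\section{Endoscopic transfer at bounded level}\label{endoscopy}

\subsection{The stable trace formula}

Let $\widetilde G$ be a connected reductive group or a twisted space over $k$, and let $\Sigma$ be a sufficiently large finite set of places. Let $c$ be a family of Satake parameters outside $\Sigma$, and $\zeta$ an infinitesimal character. For a test function $f=f_\infty f_{\rm fin}$ at $\Sigma$, write $I^{\widetilde G}_{c,\zeta}(f)$ for the $(c,\zeta)$-component of the discrete part of the trace formula.

For a connected group, this is a linear combination of traces of $f$ on induced representations, composed with intertwining operators. The inducing data are discrete automorphic representations of Levi subgroups $M$. They have a prescribed character on $A_M^+$, and are fixed by a regular element of the Weyl group of $M$.

The stabilization \cite[X.8]{MW2} (see also \cite[Ch.~3]{Ar}) states that
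\begin{equation}\label{stab}
I^{\widetilde G}_{c,\zeta}(f)=\sum_{G'}a(G')\sum_{(c',\zeta')\mapsto(c,\zeta)}S^{G'}_{c',\zeta'}(f^{G'}).
\end{equation}
Here $G'$ runs over the finitely many elliptic endoscopic data unramified outside $\Sigma$, and the $S^{G'}_{c',\zeta'}$ are stable. The transfer $f^{G'}$ is defined place by place. The map $\zeta'\mapsto\zeta$ is given by the inclusion of dual tori, shifted by a fixed element centralizing $\widehat{G'}$. When a datum requires an auxiliary central extension, all representations have a fixed character on its kernel. This does not affect the counts below.

\begin{lemma}\label{descent}
Fix $f_{\rm fin}$. Suppose that the term of $G'$ in \eqref{stab} is nonzero for some $f_\infty$. Then $(c,\zeta)$ comes from an inducing datum as above on a Levi subgroup $M$ of an iterated elliptic endoscopic group of $G'$. The group $M$ and the embeddings lie in a finite set, and the level is bounded, independently of $(c,\zeta)$.
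\end{lemma}

\begin{proof}
For the quasi-split group $G'$, formula \eqref{stab} expresses $S^{G'}$ as $I^{G'}$ minus the terms of smaller groups. By induction on the dimension, $I^{G''}_{c'',\zeta''}(f'')\neq0$ for some iterated endoscopic group $G''$, some $(c'',\zeta'')\mapsto(c,\zeta)$, and an iterated transfer $f''$. There are finitely many chains of groups. The finite components $f''_{\rm fin}$ may be chosen once and for all, so they are bi-invariant under fixed compact open subgroups. A contributing induced representation thus has bounded level, and so does its inducing datum.
\end{proof}

\subsection{Proof of Proposition \ref{transfer}}

The group $G^c$ is anisotropic, so $I_{c,\zeta}$ is the trace on a subspace of $L^2$. Take $f_{\rm fin}$ to be the characteristic function of the level subgroup. For the invariants $(c,\zeta)$ of any member of the family, the trace is nonzero for some $f_\infty$, and Lemma \ref{descent} applies.

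The resulting $M$ is a product of general linear groups over $k'$ and quasi-split classical groups. The standard representation restricts to the sum of the standard representations of the factors and the conjugate duals of the linear ones. Each summand is twisted by a conjugate self-dual character from a finite set \cite{Ar,Mok}. On a linear factor, the representation has the form $\tau[n]$ by \cite{MW0}. It is conjugate self-dual because it is fixed by a regular Weyl element, and $\tau$ has bounded conductor because the level is bounded.

It remains to treat a discrete representation $\pi'$ of bounded level on a quasi-split classical group. By \cite[Theorems 1.5.1, 1.5.2]{Ar} and \cite[Theorems 2.5.1, 2.5.2]{Mok}, it has a parameter $\Pi'=\boxplus\,\tau_i[n_i]$ of the stated form, with matching infinitesimal character. Unramified members of a local packet carry the trivial character of the component group. The twisted fundamental lemma then shows that $\Pi'$ is unramified outside $\Sigma$, with matching Satake parameters.

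To bound the conductor at $\Sigma$, we use the doubling $\gamma$-factors of Lapid and Rallis \cite{LR}. These are multiplicative under parabolic induction, agree with the Artin factors at infinite places, and appear in the functional equation of the partial standard $L$-function. Comparing functional equations gives
\[
\prod_{v\in\Sigma}\gamma(s,\pi'_v)=\prod_{v\in\Sigma}\gamma(s,\Pi'_v).
\]
By Stirling's formula, the quotient of the archimedean parts tends to $1$ in modulus as $\Im s\to\infty$ with $\Re s$ fixed. The same is therefore true of the finite parts.

At a finite place, let $o_v$ denote the order at $0$ of a $\gamma$-factor, viewed as a rational function of $q_v^{-s}$. Letting $\Re s\to\infty$, we deduce that
\[
\prod_{v\in\Sigma\text{ finite}}q_v^{o_v(\pi')}=\prod_{v\in\Sigma\text{ finite}}q_v^{o_v(\Pi')}.
\]
By multiplicativity, $o_v(\pi')$ depends only on the Bernstein component of $\pi'_v$. So the left side is bounded. On the right, $o_v(\Pi')$ is at least the conductor exponent of each $\tau_i$ above $v$, minus a constant. The conductors are therefore bounded.\qed

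\subsection{Proof of Proposition \ref{selfdual}}

In (a) and (b), the representation $\tau\boxtimes\eta$ of $\GL_m\times\GL_1$ is stable under
\[
(g,x)\mapsto({}^tg^{-1},x\det g).
\]
In (c), the representation $\tau$ of $\Res_{k'/k}\GL_m$ is stable under the conjugate inverse transpose. Let $\widetilde G$ be the corresponding twisted space, and let $(c,\zeta)$ be the invariants of this representation. By multiplicity one and Jacquet--Shalika, $I^{\widetilde G}_{c,\zeta}$ is a nonzero multiple of the product of its local twisted characters.

We claim that $f_{\rm fin}$ can be taken from a fixed finite set. At a finite $v\in\Sigma$, fix a compact open subgroup which is stable under the twist and under which every member of the family has a fixed vector. Each twisted character is a nonzero linear form on the Hecke algebra of this level. That algebra is a finitely generated module over its center \cite{Be}, and the center acts on irreducible modules by scalars. So the form is nonzero on one of finitely many generators, which proves the claim.

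Lemma \ref{descent} now shows that $\zeta$ comes from a discrete representation of bounded level on one of finitely many groups $M$. The real part of its infinitesimal character at $w$ is fixed and central, since $\zeta_w$ is imaginary. So Proposition \ref{weyl} applies. The group $\widehat M$ has full rank in $\widehat{G'}$. Moreover, $e(M)+\dim A_M$ is at most the dimension of a Borel subgroup of $\widehat M$ if $w$ is real, and at most $\dim\widehat M$ if $w$ is complex.

In (c), we have $\widehat{G'}=\GL_{m_1}\times\GL_{m_2}$ with $m_1+m_2=m$. This gives the first two bounds. For the last, either $\widehat M\ne\GL_m$ and its Borel subgroup is smaller, or the central component of $\zeta_w$ is fixed.

In (a), the group $\widehat{G'}$ is the connected similitude group of the sum of a symmetric form of rank $m_1$ and an alternating form of rank $m_2$, where $m_1+m_2=m$. It is isogenous to $\GL_1\times\SO_{m_1}\times\Sp_{m_2}$, and $\dim A_M\geqslant1$. Borel subgroups of $\SO_{2j+1}$ and $\Sp_{2j}$ have dimension $j(j+1)$, and those of $\SO_{2j}$ have dimension $j^2$. This gives (a). It also gives (b), provided that we can exclude the datum $G'_0$ with $m_1=0$.

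As a function of the component at $v_1$, the term of $G'_0$ in \eqref{stab} is the transfer of a stable virtual character, with infinitesimal characters in a finite set. Such characters are spanned by finitely many stable standard characters. By twisted spectral transfer \cite{Me} and parabolic induction, these transfer to multiples of twisted characters of standard modules whose parameters factor through $\widehat{G'_0}=\operatorname{GSp}_m$.

The generic representation $\tau_{v_1}\boxtimes1$ is itself a standard module, and by hypothesis it is not one of these. Twisted characters of distinct standard modules are linearly independent. We may therefore choose $f_{v_1}$ to annihilate the term of $G'_0$ but not the left side of \eqref{stab}. Some other term is then nonzero, and we apply Lemma \ref{descent} to that term.\qed

\section{Bounds for the cuspidal spectrum}\label{cuspidal}

We now prove Proposition \ref{weyl}. As in \cite{BM2}, we integrate a pointwise bound over a truncated Siegel set. A sharper count of unipotent elements avoids the logarithmic loss.

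\subsection{Reduction to cusp forms on a semisimple group}

A discrete representation which is not cuspidal has a cuspidal exponent, along a proper parabolic, whose real part is nonzero on $M_{\rm der}$ \cite[I.4.11]{MW1}. Then $\Re\zeta_w$ is nonzero on some coroot. So all members of the family are cuspidal.

Let $Z$ be the connected center of $M$. The central characters lie in a coset of the dual of a compact abelian Lie group $Z(k)A_M^+\backslash Z(\A_k)/K_Z$. Their differentials therefore lie in a translate of a discrete group. They are bounded at $v\ne w$ and on the compact part of $Z(k_w)$. By the condition on $A_M^+$, they are also bounded on $A_M(k_w)$. There are thus $O(T^{e(M)-e(M_{\rm der})})$ possible central components of $\zeta$, and $O(1)$ if that of $\zeta_w$ is bounded.

By finiteness of class numbers, one of finitely many fixed translates of each form restricts to a nonzero cusp form of bounded level on $M_{\rm der}$. We may therefore assume that $M$ is semisimple.

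Let $K_{M,\infty}$ be a maximal compact subgroup at infinity. The norm of a lowest $K_{M,\infty}$-type is bounded in terms of $\Re\zeta$ \cite{Vo}. It thus suffices to bound the number of orthonormal cusp forms $\phi_i$ which have one fixed $K_{M,\infty}$-type, one fixed level $K_M$, and infinitesimal characters as in the proposition, of norm at most $T$.

\subsection{A pointwise bound}

Let $B_T$ be the product of $K_M$ with the set of elements of $M(k_\infty)$ which move the base point by at most $1/T$ at $w$, and by at most $1$ at the other places. Let $\Delta_v$ be the elliptic Laplacian on $M(k_v)$. The operator $T^{-2}\Delta_w+\sum_{v\neq w}\Delta_v$ preserves the span of the $\phi_i$, and has norm $O(1)$ there. Apply the Sobolev inequality on $gB_T$ to an arbitrary element of this span, after rescaling the metric at $w$ by $T$. This gives
\begin{equation}\label{pointwise}
\sum_i|\phi_i(g)|^2\ll T^{e(M)}n(g),\qquad n(g)=\#\bigl(M(k)\cap gB_TB_T^{-1}g^{-1}\bigr).
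\end{equation}

Fix a minimal parabolic subgroup, with Levi $M_0$ and modular character $\delta$. Points of a Siegel set have the form $g=ax$, where $x$ lies in a compact set and $a\in A_{M_0}^+$ satisfies $a^\alpha\gg1$ for the simple roots $\alpha$. We claim that
\begin{equation}\label{unip}
n(ax)\ll\delta(a)\prod_{\alpha\text{ simple}}(a^{-\alpha}+T^{-1}).
\end{equation}
Let $P$ be the standard parabolic whose unipotent radical $U$ contains exactly the simple roots with $a^\alpha>C$, for a large constant $C$. If $\gamma$ is counted by $n(ax)$, then $a^{-1}\gamma a$ lies in a fixed compact set. By reduction theory, $\gamma$ lies in $P(k)$, and its Levi component lies in a fixed finite set.

Two such elements with the same Levi component differ by some $u\in U(k)$. The element $a^{-1}ua$ is bounded, and at $w$ it moves a point of a fixed compact set by $O(1/T)$. By the Iwasawa decomposition, it is $1+O(1/T)$ at $w$. Hence $\log u$ lies in a fixed lattice, and its component along a root $\beta$ is $O(a^\beta)$ at all infinite places and $O(a^\beta/T)$ at $w$. If the root space has dimension $D$ over $\Q$, this leaves $O\bigl(a^{D\beta}(a^{-\beta}+T^{-1})\bigr)$ choices. Multiplying over the roots of $U$ proves \eqref{unip}.

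\subsection{Proof of Proposition \ref{weyl}}

The proof of the rapid decay of cusp forms \cite[I.2.10--12]{MW1} bounds $\|a\|\,|\phi_i(ax)|$ by a fixed Sobolev norm of $\phi_i$, and hence by a fixed power of $T$. At least half of the mass of each $\phi_i$ therefore lies in the region $\|a\|\leqslant T^A$, for a fixed $A$. The measure on the Siegel set is $\delta(a)^{-1}da$ in the variable $a$. Integrating \eqref{pointwise} over this region and using \eqref{unip}, we find that the number of $\phi_i$ is
\[
\ll T^{e(M)}\prod_{\alpha\text{ simple}}\Bigl(1+\frac{\log T}T\Bigr)\ll T^{e(M)}.\qed
\]

\section{Amplification and real orbital integrals}

\subsection{Growth of orbital integrals}

For a semisimple $\gamma\in G_{v_0}$ with centralizer $I$, put
\[
V_\gamma(\epsilon)=\operatorname{vol}\{g\in I\backslash G_{v_0}:\operatorname{dist}(go,\gamma go)\leqslant\epsilon\}.
\]
Comparing orbital integrals at two scales, uniformly in $\gamma$, is an idea used by Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}. We need such a comparison at small scales, with an explicit exponent.

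\begin{lemma}\label{growth}
For semisimple $\gamma\ne1$ and $0<\epsilon\leqslant\frac12$, we have
\[
V_\gamma(\epsilon)\ll\epsilon^\kappa\log(1/\epsilon)\,V_\gamma(2).
\]
The implied constant depends only on $S$.
\end{lemma}

\begin{proof}
After conjugation, $\gamma=ue^Z$, where $u$ fixes $o$ and centralizes $Z\in\p=T_oS$. The displacement of $\gamma$ is then least at $o$. The orbit $Io$ is totally geodesic, and it is proper since $\p$ generates the Lie algebra. Its normal space $\p^\perp$ at $o$ therefore has dimension at least $i(S)\geqslant\kappa$.

For $X\in\p$, let $A_X$ be the nonnegative square root of $(\operatorname{ad}X)^2$ on $\p$. Use normal coordinates about $Io$, and polar coordinates $tX$ on $\p^\perp$, normalized so that $A=A_X$ has operator norm $1$. The Jacobi equation shows that the measure along the ray is $j(t)\,dt/t$, where
\[
j(t)=\det(\cosh tA)\cdot\det\Bigl(\operatorname{pr}_{\p^\perp}\frac{\tanh tA}{A}\Big|_{\p^\perp}\Bigr).
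\]
It suffices to prove the inequality on each ray.

The positive roots not orthogonal to $\tilde\alpha$ are permuted by $-s_{\tilde\alpha}$. Their sum, with multiplicities, is therefore $\langle\rho,\tilde\alpha^\vee\rangle\tilde\alpha$. Conjugating $X$ into the positive chamber, we obtain $\tr A\geqslant\langle\rho,\tilde\alpha^\vee\rangle\geqslant\kappa$. For $t\leqslant1$ we have $j(t)\asymp t^{\dim\p^\perp}$. For all $t$, the first factor of $j(t)$ is $\asymp e^{t\tr A}$, and the second is increasing. Hence
\begin{equation}\label{mono}
j(t)\sinh^{-\kappa}t\ll j(t')\sinh^{-\kappa}t'\qquad(0<t\leqslant t').
\end{equation}

Let $D(t)$ be the displacement of $\gamma$ at $\sigma(t)=e^{tX}o$. This is convex and least at $0$. Suppose that $D(t_0)\leqslant\epsilon$ with $t_0>0$. We claim that
\begin{equation}\label{disp}
D(t)\leqslant2\epsilon\sinh t/\sinh t_0\qquad(t\geqslant t_0).
\end{equation}
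Join $\sigma(0)$ to $\gamma\sigma(0)$, and $\sigma(t_0)$ to $\gamma\sigma(t_0)$, by geodesics parametrized by $y\in[0,1]$. Let $\sigma_y$ be the geodesic which passes through the corresponding points at times $0$ and $t_0$. The function $(go,g'o)\mapsto\log\|\Ad(g^{-1}g')\|$, with the operator norm, is convex on $S\times S$. This follows from the monotonicity of weighted geometric means of positive matrices. So the operator $A_y$ attached to the velocity of $\sigma_y$ has norm at most $1$.

In a parallel frame, the variation field $\partial_y\sigma_y$ is
\[
\mathcal J(t)=\frac{\sinh tA_y}{\sinh t_0A_y}\mathcal J(t_0)-\frac{\sinh(t-t_0)A_y}{\sinh t_0A_y}\mathcal J(0).
\]
Both $\mathcal J(0)$ and $\mathcal J(t_0)$ have length at most $\epsilon$, and both operators have norm at most $\sinh t/\sinh t_0$. Integrating in $y$ proves \eqref{disp}.

Define $t_1$ by $\sinh t_1=\epsilon^{-1}\sinh t_0$. Then $D\leqslant2$ on $[0,t_1]$, and $t_1\leqslant t_0+\log(1/\epsilon)$. By \eqref{mono},
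\[
\int_0^{t_0}j(t)\frac{dt}t\ll\frac{j(t_0)}{1+t_0},\qquad\int_{t_0}^{t_1}j(t)\frac{dt}t\gg\frac{\epsilon^{-\kappa}j(t_0)}{1+t_1}.
\]
Comparing these bounds and taking the supremum over $t_0$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{amp}}

Extend the chosen maximal torus of $H$ to a maximal $F$-torus of $G$. For large $P$, let $\mathcal Q$ be the set of places which split this torus and have $P\leqslant q_v\leqslant2P$. Then $Q=\#\mathcal Q\asymp P/\log P$. Give $K$ volume one, and put
\[
\omega=\sum_{v\in\mathcal Q}{\bf1}_{K_v\nu(\varpi_v)K_v},\qquad\Omega=\omega*\omega^*\geqslant0.
\]
The double coset of $\nu(\varpi_v)$ contains $\asymp q_v^a$ cosets of $K_v$, of which $\gg q_v^b$ meet $H(F_v)$; see \cite[\S\S2.7, 4.3]{BM}. Hence $\Omega(1)\asymp QP^a$ and $\int\Omega\asymp(QP^a)^2$. Define $T$ by $T^\kappa=QP^a$, and put $t=T^{-2}$.

Let $\psi_i$ be an orthonormal basis of Hecke--Maass forms on $Y_K$, and let $\omega_i$ be the eigenvalue of $\omega$ on $\psi_i$. Define
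\[
\mathcal N(\epsilon)=\int_{[G]}\sum_{1\neq\gamma\in G(F)}\Omega(g_f^{-1}\gamma g_f)\,{\bf1}_{\operatorname{dist}(go,\gamma go)\leqslant\epsilon}\,dg.
\]
For $g$ in a compact set and $\epsilon\geqslant\frac12$, each coset of $K$ accounts for $O(e^{C\epsilon})$ elements $\gamma$. So $\mathcal N(\epsilon)\ll e^{C\epsilon}\int\Omega$ in this range.

Every $\gamma$ is semisimple, since $G$ is anisotropic. Unfolding writes $\mathcal N(\epsilon)$ as a sum of the $V_\gamma(\epsilon)$, with nonnegative coefficients independent of $\epsilon$. For $\epsilon\leqslant\frac12$, Lemma \ref{growth} therefore gives $\mathcal N(\epsilon)\ll\epsilon^\kappa\log(1/\epsilon)\int\Omega$.

At time $s\leqslant1$, the heat kernel of $S$ is positive and is $O(s^{-d/2}e^{-\operatorname{dist}^2/5s})$. A dyadic decomposition in the trace formula now yields
\begin{equation}\label{upper}
\sum_i|\omega_i|^2e^{-t\lambda_i^2/2}\ll T^d\Bigl(\Omega(1)+T^{-\kappa}\log T\int\Omega\Bigr)\ll T^dQP^a\log T.
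\end{equation}

On the other hand, $\omega_i\psi_i(o)=\int\psi_i\,dm$, where $m$ is the counting measure on the Hecke translates of $o$. This measure gives mass $\gg QP^b$ to the image of $[H]$, which is a fixed finite set. Integrating the heat kernel of $Y_K$ against $m\times m$ and keeping only the diagonal, we obtain
\begin{equation}\label{lower}
\sum_i|\omega_i|^2|\psi_i(o)|^2e^{-t\lambda_i^2}\gg T^dQ^2P^{2b}.
\end{equation}

If $\psi_i(o)\ll(1+\lambda_i)^\delta$ for all $i$, then \eqref{upper} and \eqref{lower} give $QP^{2b-a}\ll T^{2\delta}\log T$. For large $P$ this contradicts $\delta<\delta_0$. So $|\psi_i(o)|\geqslant\lambda_i^\delta$ along a subsequence, and the restrictions of these forms to $Y$ have the required size.\qed

\end{document}
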